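\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\eps}{\varepsilon}

\title{The embedding dimension of the space of pure quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. The least dimension of a Euclidean space in which $\CP^n$ embeds is classically known to lie between $4n-2\alpha(n)+1$ and $4n-\alpha(n)$. We determine it exactly for a set of $n$ of density $1/4$, and up to one dimension for almost all $n$. For example, if $n$ is even and $\alpha(n)$ is large, it equals $4n-2\alpha(n)+2$ when $\alpha(n)\equiv2 \pmod 4$ and $4n-2\alpha(n)+3$ when $\alpha(n)\equiv3\pmod 4$. This dimension is the minimal number of observables, acting on any finite number of copies of the system, whose expectation values determine every pure state of $\C^{n+1}$. We also obtain a new lower bound for ordinary phase retrieval.
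\end{abstract}

\section{Introduction}

Pauli asked whether position and momentum distributions determine a pure state. They do not, and Wright later proposed that three suitable observables should. In large finite dimensions this fails for a reason noticed by Gromov \cite{MP}: measurements which separate the pure states of $\C^{n+1}$ map $\CP^n$ injectively into a Euclidean space, whose dimension must be close to $4n$. Mondragon and Voroninski \cite{MV} proved that four generic orthonormal bases suffice. They obtained embeddings of $\CP^n$ in $\R^{4n}$, and noted a gap of logarithmic size between these and the topological lower bound. Kech, Vrana and Wolf \cite{KVW} then showed that topology is the only constraint once observables may act on several copies of the state. The minimal number of expectation values is then the embedding dimension $\emb(\CP^n)$. Finding this dimension is an old problem, and the best general bounds have been
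\begin{equation}\label{eq:old}
4n-2\alpha(n)+1\ \le\ \emb(\CP^n)\ \le\ 4n-\alpha(n),
\end{equation}
with improvements of one or two dimensions in some congruence classes.

In this paper we reduce the unbounded gap in \eqref{eq:old} to at most one dimension for almost all $n$, and we close it for a quarter of all $n$. Apart from one congruence class, where we find a further obstruction, the new work is on the upper bound: we prove that embeddings exist.

\subsection{Notation and conventions}
Throughout, $n\geq2$ and states are lines in $\C^{n+1}$. We write $\alpha(k)$ for the binary digit sum of $k$, $\alpha$ for $\alpha(n)$, and $\nu$ for the $2$-adic valuation. The number $\emb(\CP^n)$ is the least $m$ such that $\CP^n$ embeds smoothly in $\R^m$. ``Almost all'' refers to natural density, and all implied constants are absolute.

Homology and cohomology have coefficients in $\Ft$. We write $H$ for the corresponding Eilenberg--Mac Lane spectrum, and $\Ext$ is taken in comodules over the dual Steenrod algebra. The spectra $KO$ and $K=KU$ are completed at $2$, and $J$ is the fibre of $\psi^3-1:KO\to KO$. For a finite spectrum $M$, $J\wedge M$ is its $K(1)$-localization. Diagrams, colimits and group actions on spectra are homotopy coherent.

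For a virtual real bundle $V$ over a finite complex $X$, let $\Gamma(X;V)$ be the spectrum of sections of the fibrewise sphere $S^V$. It is dual to the Thom spectrum $X^{-V}$. A $d$-cell of $X$ contributes a cell of dimension $\operatorname{rank}V-d$, and the Thom isomorphism identifies $H_*\Gamma(X;V)$ with $H^*X$ up to regrading. We write $\Gamma(X,X';V)$ for the fibre of restriction to $X'$. The zero section of an actual bundle $V$ is its Euler class in $\pi_0\Gamma(X;V)$.

\subsection{Connections to prior work}
The lower bound in \eqref{eq:old} is due to Atiyah and Hirzebruch \cite{AH}. For even $n$ it was raised by one when $\alpha\equiv2$ and by two when $\alpha\equiv3\pmod4$ \cite{SS,Mayer}. We show that both of these refinements are sharp for large $\alpha$. The upper bound comes from Milgram's bilinear maps and their successors \cite{Milgram,Steer,Mukherjee}, and it meets the known lower bounds only when $\alpha\le3$. Heinosaari, Mazzarella and Wolf \cite{HMW} brought these results into tomography, and Wang and Xu \cite{WX} developed them for phase retrieval. For immersions, optimal results with small $\alpha$ were obtained by obstruction theory \cite{DM,Davis}.

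Several ideas below come from earlier work. Divisibility of binomial coefficients drives the obstruction theory of Davis and Mahowald \cite{DM}. Crabb \cite{Crabb} used Euler classes in real $K$-theory, with Adams operations, to obstruct immersions. Proving that a geometric obstruction has high Adams filtration, and then applying a vanishing line, is the strategy of Stolz and of Burklund, Hahn and Senger \cite{BHS} for highly connected manifolds. We use the banded vanishing line of \cite{BHS}, announced by Mahowald and sharpened by Chang \cite{Chang}. Our squaring argument is related to the Tate diagonal \cite{NS}.

\subsection{Outline of proof strategy}
As in \cite{MV}, separating states means detecting every rank-two Hermitian matrix with eigenvalues $1,-1$. By Haefliger's theorem, the only obstruction to an embedding in $\R^m$ is an Euler class $\gamma^m$ on the manifold $B$ of such matrices modulo sign.

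We first prove that $\gamma^m$ has Adams filtration $\alpha-O(\log\alpha)$. On an auxiliary manifold over $B$, the class $\gamma^2$ behaves like $x+y$, where $x^{n+1}=y^{n+1}=0$. A homotopical form of the congruence $(x+y)^2\equiv x^2+y^2$ converts each factor of $2$ in a binomial coefficient into one step of Adams filtration. We do this equivariantly for the exchange of $x$ and $y$, so that the conclusion descends to $B$.

Filtration this high forces the obstruction onto a few top cells of $B$, where it is detected by $J$. We then compute it there, using the real $K$-theory of the Grassmannian of planes. The same computation gives the lower bounds.

\section{Statement of main results}

Call $n$ \emph{regular} if no integer in $[n-\alpha^{1/10}-2,\,n]$ is divisible by a power of two exceeding $\alpha^{1/5}$. Almost all $n$ are regular. Indeed, almost all $n\in[2^L,2^{L+1})$ have $L/3\le\alpha\le L+1$, and the proportion of these which are not regular is $O(L^{-1/10})$.

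\begin{theorem}\label{thm:main}
Write $\emb(\CP^n)=4n-2\alpha(n)+\eps(n)$. There is an absolute constant $\alpha_0$ such that, whenever $\alpha(n)\ge\alpha_0$, we have $1\le\eps(n)\le4$, and $\eps(n)$ is as follows:
\[
\begin{array}{c|cccc}
\alpha(n)\bmod 4&0&1&2&3\\ \hline
n\text{ even}&3\text{ or }4&(1\text{ or }2)^*&2&3\\
n\text{ odd}&1\text{ or }2&1\text{ or }2&1\text{ or }2&(1\text{ or }2)^*
\end{array}
\]
In the two starred entries the upper bound $2$ is asserted for regular $n$. The lower bounds in the table hold for every $n\ge2$, and apply to all continuous injections.
\end{theorem}

Since $\alpha(n)\geq\alpha_0$ for almost all $n$, the table gives the exact value on a set of density $1/4$. It also gives, for almost all $n$, the least $k$ such that $\CP^n$ embeds smoothly in $\C^k$. This is $2n-\alpha+2$ if $n$ is even and $\alpha\equiv0,3\pmod4$, and $2n-\alpha+1$ otherwise. We have not computed $\alpha_0$, and we do not decide between the two values in the remaining entries.

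\begin{corollary}\label{cor:obs}
Let $\mu(n)$ be the least number of Hermitian operators $A_i$ on $(\C^{n+1})^{\otimes k}$, with $k$ arbitrary, such that the numbers $\langle v^{\otimes k},A_iv^{\otimes k}\rangle$ determine every unit vector $v$ up to phase. If $\alpha(n)\ge\alpha_0$, then $\mu(n)=4n-2\alpha(n)+\eps(n)$.
\end{corollary}

To see this we follow \cite{KVW}. A smooth embedding can be approximated in $C^1$ by real polynomials in the entries of $vv^*$, and a close approximation is still an embedding. Each such polynomial is an expectation value on sufficiently many copies. Conversely, separating expectation values give a continuous injection, and Lemma \ref{lem:reduce} below replaces it by a smooth embedding in the same space. One may equally use polynomials in the outcome probabilities of the four bases of \cite{MV}, so no entangled measurement is needed.

\subsection{Measurements on a single copy}
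Our embeddings are not explicit, and we do not show that $k=1$ suffices in Corollary \ref{cor:obs}. For one copy, Theorem \ref{thm:main} shows how much the embedding obstruction can give. It also raises the lower bounds of \cite{HMW,WX} by two in one congruence class.

\begin{corollary}
If $n$ is even and $4\mid\alpha(n)$, then any family of vectors in $\C^{n+1}$ which is injective modulo phase has at least $4n-2\alpha(n)+4$ members.
\end{corollary}

Indeed, dividing $M$ intensities by their sum maps $\CP^n$ injectively into an affine space of dimension $M-1$.

\section{Proof of the main result}

Let $\widetilde B$ be the manifold of rank-two Hermitian matrices on $\C^{n+1}$ with nonzero eigenvalues $1,-1$. Put $B=\widetilde B/\pm1$, and let $\sigma$ be the real line bundle with fibre $\R X$ over $\pm X$. Let $\gamma$ be the Euler class of $\sigma$, so that $\gamma^m\in\pi_0\Gamma(B;m\sigma)$.

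\begin{lemma}\label{lem:reduce}
If $\CP^n$ injects continuously into $\R^m$, then $\gamma^m=0$. If $m\ge3n+2$ and $\gamma^m$ vanishes after $2$-completion, then $\CP^n$ embeds smoothly in $\R^m$.
\end{lemma}
\begin{proof}
Regard states as rank-one projections. An injection $f$ gives an odd map $\rho-\rho'\mapsto f(\rho)-f(\rho')$ on $\widetilde B$ without zeros. This is a nowhere zero section of $m\sigma$.

For the converse, $\gamma^m$ pulls back to zero on $\widetilde B$. Pullback followed by transfer is induced by a fibrewise map of degree two, so $\gamma^m$ is $2$-power torsion. The hypothesis therefore gives $\gamma^m=0$. Since $\dim B=4n-2<2m-2$, we are in the stable range, where vanishing of the Euler class gives a nowhere zero section \cite{CJ}. We obtain an odd map $\widetilde B\to S^{m-1}$. Evaluating it on the normalized difference of two distinct states gives an equivariant map from the deleted product of $\CP^n$ to $S^{m-1}$. By Haefliger's theorem \cite{Haefliger}, a closed $d$-manifold with such a map embeds smoothly in $\R^m$ provided $2m\ge3(d+1)$.
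\end{proof}

Let $\Gr$ be the Grassmannian of planes in $\C^{n+1}$, $W$ its tautological bundle, and $\ad$ the rank-three bundle of traceless Hermitian endomorphisms of $W$. Then $B$ is the projective bundle of $\ad$. The Schubert cells of $\Gr$ are indexed by $0\le b\le a\le n-1$ and have dimension $2(a+b)$. For even $\ell$ with $0<\ell<n$, let $\Gr_\ell$ be the subcomplex of cells with $b<n-\ell$, and let $B_\ell$ be its preimage in $B$. We filter $B$ by Schubert cells and then by cells of the fibre $\RP^2$. By the Leray--Hirsch theorem, this filtration gives short exact sequences in cohomology.

We use the filtered model of the Adams spectral sequence \cite{GIKR,Pstr,BHS}. For a finite spectrum $M$, put
\[
F^kM=\operatorname{Tot}\,\tau_{\ge k}\bigl(M\wedge H^{\wedge(\bullet+1)}\bigr),\qquad \gr^kM=F^kM/F^{k+1}M,
\]
and let $\tau:F^{k+1}M\to F^kM$ be the transition map. The following properties are standard.
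\begin{enumerate}
\item[(F1)] The functor $F$ is lax symmetric monoidal. It gives a complete filtration of $M^\wedge_2$, with $\pi_0F^0M=\pi_0M^\wedge_2$ and $\pi_i\gr^kM=\Ext^{k-i,k}(\Ft,H_*M)$.
\item[(F2)] It preserves cofibre sequences which are short exact in homology, and $F^k\Sigma M=\Sigma F^{k-1}M$.
\item[(F3)] The filtered spectrum $FM/\tau$ is $G(H_*M)$, compatibly with products. Here the $k$-th term of $G$ is the $k$-fold suspension of the cobar complex in internal degree $k$, and the transition maps are zero. The functor $G$, from comodules to filtered $H$-modules, is exact and lax symmetric monoidal.
\item[(F4)] If $k>j/2+2$, then $\pi_0F^k\Sigma^{-j}(S/2)=0$, and also $\pi_0F^kS^{-j}=0$ when $j\ne0$. This is Adams's vanishing theorem \cite{Adams}.
\end{enumerate}

We now state three intermediate results, which are proved in the following subsections. Put $N=2n-\alpha$.

\begin{theorem}\label{thm:filt}
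If $\alpha$ is large and $m\ge2N$, then $\gamma^m$ lifts to $\pi_0F^k\Gamma(B;m\sigma)$ with $k=\alpha-O(\log\alpha)$.
\end{theorem}

\begin{lemma}\label{lem:detect}
Let $\alpha$ be large and $d=\lfloor\alpha^{1/4}\rfloor$. Suppose that a finite spectrum $M$ has a filtration, short exact in homology, with at most $d$ layers, each a wedge of spheres $S^{-j}$ with $2\alpha-d\le j\le2\alpha$. Then an element of $\pi_0F^{\alpha-d}M$ which maps to zero in $\pi_0(J\wedge M)$ maps to zero in $\pi_0M^\wedge_2$.
\end{lemma}

\begin{theorem}\label{thm:K}
\begin{enumerate}
\item[(i)] The class $\gamma^{2N}$ is nonzero. For even $n$, so is $\gamma^{2N+1}$ if $\alpha\equiv2\pmod 4$, and so is $\gamma^{2N+2}$ if $\alpha\equiv0,3\pmod4$.
\item[(ii)] Let $\alpha$ be large, let $\ell$ be the least even integer with $\ell\ge\alpha^{1/10}$, and put $\ell'=\ell+2\lfloor\alpha^{1/5}\rfloor$. Let $\eps$ be the largest value in the relevant entry of the table, or $4$ if that entry is starred and $n$ is not regular. Put $m=2N+\eps$. If $\xi\in\pi_0\Gamma(B,B_\ell;(2N+1)\sigma)^\wedge_2$ lifts $\gamma^{2N+1}$, then $\gamma^{\eps-1}\xi$ maps to zero in $\pi_0\bigl(J\wedge\Gamma(B,B_{\ell'};m\sigma)\bigr)$.
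\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bounds follow from Theorem \ref{thm:K}(i) and Lemma \ref{lem:reduce}.

For the upper bounds, take $\ell,\ell',\eps,m$ as in Theorem \ref{thm:K}(ii), and lift $\gamma^{2N+1}$ to $F^k$ by Theorem \ref{thm:filt}. Since $2N+1$ is odd, $\Gamma(\RP^2;(2N+1)\sigma)$ is an extension of a shifted Moore spectrum $S/2$ by an odd-dimensional sphere. Also $\dim B_\ell\le4n-2\ell-2$. Hence $\Gamma(B_\ell;(2N+1)\sigma)$ is built, by sequences short exact in homology, from spectra $\Sigma^{-j}(S/2)$ and odd spheres $S^{-j}$ with $j\le2\alpha-2\ell-3$. For large $\alpha$ we have $k>\alpha-\ell+1$, so (F2) and (F4) give
\[
\pi_0F^k\Gamma(B_\ell;(2N+1)\sigma)=0.
\]
Our class therefore comes from some $\xi\in\pi_0F^k\Gamma(B,B_\ell;(2N+1)\sigma)$.

The cells of $B$ outside $B_{\ell'}$ have dimensions between $4n-4\ell'$ and $4n-2$. As $\ell'=O(\alpha^{1/5})$, Lemma \ref{lem:detect} applies to $M=\Gamma(B,B_{\ell'};m\sigma)$, and $k\ge\alpha-d$. Together with Theorem \ref{thm:K}(ii), it shows that $\gamma^{\eps-1}\xi$ is zero in $\pi_0M^\wedge_2$. So $\gamma^m$ vanishes after completion, and Lemma \ref{lem:reduce} gives the embedding.
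\end{proof}

\subsection{An auxiliary manifold}

Since $\nu\binom{a+b}{a}=\alpha(a)+\alpha(b)-\alpha(a+b)$ and digit sums are subadditive,
\begin{equation}\label{eq:binom}
\nu\binom{a+b}{a}\ \ge\ \alpha(a)-\alpha(a-b)\ \ge\ \alpha-\alpha(n-a)-\alpha(a-b)\qquad(0\le b\le a\le n).
\end{equation}

Let $P\to B$ be the bundle of complex lines $L_1\subset W$, and let $L_2$ be the orthogonal complement of $L_1$ in $W$. Let $\iota$ be the involution of $P$ over $B$ which exchanges $L_1$ and $L_2$. Define
\[
Y=\{(\pm X,L_1)\in P:\ \langle Xv,v\rangle=0\text{ for }v\in L_1\}.
\]
This submanifold is preserved by $\iota$, and on it $XL_1=L_2$, so that $L_2\cong L_1\otimes\sigma$. Write $x,y$ for the mod $2$ Chern classes of $L_1,L_2$, and put $w=w_1(\sigma)$. Then $x+y=w^2$ on $Y$. Projecting the standard basis of $\C^{n+1}$ gives nowhere zero sections of $(n+1)L_1$ and $(n+1)L_2$, which are exchanged by $\iota$.

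Below, homotopy fixed points $(\cdot)^{h\iota}$ are always taken after applying $F$.

\begin{lemma}\label{lem:Y}
Let $1\le q=2n-s\le 2n$ and $1\le k\le\alpha-2\log_2(s+1)-2$. Then the pullback of $\gamma^{2q}$ is zero in $\pi_0\bigl((F^0/F^k)\Gamma(Y;2q\sigma)\bigr)^{h\iota}$.
\end{lemma}

\begin{proof}
\emph{Step 1: monomial ideals.} Consider the poset of monomials in three letters $x,y,t$, with an arrow from each monomial to each of its divisors. For $q\ge1$ define a diagram of spectra on this poset by
\[
A_q(x^ay^bt^i)=F^i\Gamma(Y;2q\sigma-aL_1-bL_2).
\]
Here $aL$ means $L\otimes\R[T]_{<a}$, included in $(a+1)L$ by multiplication by $T$. The arrows in the $x$ and $y$ directions are dual to these inclusions, and the arrow in the $t$ direction is $\tau$.

The isomorphisms
\[
\R[T]_{<a}\oplus\R[T]_{<a'}\to\R[T]_{<a+a'},\qquad(f,g)\mapsto(T-1)^{a'}f(T)+T^ag(T-1),
\]
are natural in $(a,a')$ if raising $a'$ acts on the target by $T-1$. Deform $T-1$ to $T$ through the maps $T-\lambda$, $0\le\lambda\le1$, which are injective and commute with $T$. This gives equivalences $S^{aL}\wedge S^{a'L}\simeq S^{(a+a')L}$ natural in $(a,a')$ and in $L$. With (F1) we obtain natural pairings
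\[
A_q(\mu)\wedge A_{q'}(\mu')\to A_{q+q'}(\mu\mu').
\]
All these constructions are equivariant for $\iota$, which also exchanges the letters $x$ and $y$.

For an $\iota$-invariant monomial ideal $I$, put $A_q(I)=\operatorname{colim}_{\mu\in I}A_q(\mu)$. The monomials of $I$ with all exponents below a large bound form a finite cofinal subposet $I_0$. We write $\gamma^{2q}\in I$ if the pullback of $\gamma^{2q}$ lifts from $\pi_0A_q(1)^{h\iota}$ to $\pi_0A_q(I)^{h\iota}$. The pairings show that
\begin{equation}\label{eq:prod}
\gamma^{2q}\in I,\quad\gamma^{2q'}\in I'\quad\Longrightarrow\quad\gamma^{2(q+q')}\in II'.
\end{equation}

Let $\bar A_q(\mu)=A_q(\mu)/A_q(t\mu)$, so that $\bar A_q(I)=A_q(I)/A_q(tI)$. By (F3), $\bar A$ is obtained by applying $G$ to the comodules $H_*\Gamma(Y;2q\sigma-aL_1-bL_2)$. Under the Thom isomorphism their arrows are multiplication by $x$ and $y$, and their pairing is the cup product, which is strictly commutative. Consequently the pairing on $\bar A$ is $H$-linear and coherently symmetric. We need no symmetry for $A$ itself.

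\medskip\noindent\emph{Step 2: $\gamma^2\in(x,y,t)$.} The cofibre of $A_1((x,y,t))\to A_1(1)$ is the zeroth term of $G$ applied to the Thom-twisted Koszul complex of $x,y$ on $H^*Y$. The image of $\gamma^2$ is represented by the invariant primitive element $x+y$, times the Thom class.

The same complex and element are defined over $\Ft[x,y]$, using the total Stiefel--Whitney classes $1+x$, $1+y$ and $1+x+y$ for the twists. Truncating in a large degree makes this a complex of finite comodules, and it maps equivariantly to the complex for $Y$. The universal complex has an equivariant quasi-isomorphism to a shift of $\Ft[x,y]/(x,y)$, which sends $x+y$ to zero. Thus our class is equivariantly null.

\medskip\noindent\emph{Step 3: squaring.} Let $I^{[2]}$ be the ideal generated by the squares of the monomials of $I$. We claim that
\begin{equation}\label{eq:frob}
\gamma^{2q}\in I\quad\Longrightarrow\quad\gamma^{4q}\in I^{[2]}+tI^2.
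\end{equation}
Let $u\in\pi_0A_q(I)^{h\iota}$ be a lift. The map from $A_{2q}(I^2)$ to its quotient by $A_{2q}(I^{[2]}+tI^2)$ factors through
\[
E=\bar A_{2q}(I^2)/\bar A_{2q}(I^{[2]}).
\]
It therefore suffices to show that $u^2$ vanishes in $\pi_0E^{h\iota}$.

Work with $H$-modules carrying an action of $\iota$, and let $\Sigma_2$ exchange the two factors of a product. Put
\[
O=\operatorname{cofibre}\Bigl(\operatorname*{colim}_{\mu\in I_0}\bar A_q(\mu)\otimes_H\bar A_q(\mu)\longrightarrow\operatorname*{colim}_{(\mu,\mu')\in I_0\times I_0}\bar A_q(\mu)\otimes_H\bar A_q(\mu')\Bigr).
\]
The tensor square of $u$ gives a $\Sigma_2$-equivariant map $H\to O$. Since $\mu^2\in I^{[2]}$, multiplication gives a $\Sigma_2$-equivariant map $O\to E$, where the action on $E$ is trivial. Their composite is the image of $u^2$.

The simplices of the nerve of $I_0\times I_0$ which are not in the diagonal are permuted freely by $\Sigma_2$. So $O$ is a finite extension of induced objects, and the norm $O_{h\Sigma_2}\to O^{h\Sigma_2}$ is an equivalence. Our composite thus factors through the transfer $E_{h\Sigma_2}\to E$. This is $E$ tensored with the transfer $H\wedge B\Sigma_{2+}\to H$. The latter map of $H$-modules is determined by its effect on $\pi_0$, which is multiplication by $2=0$. This proves \eqref{eq:frob}.

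\medskip\noindent\emph{Step 4: iteration.} Let $I_q$ be generated by the monomials
\[
x^ay^bt^{\,i+\alpha(a)+\alpha(b)+\alpha(i)-\alpha(q)},\qquad a+b+i=q.
\]
Then $I_1=(x,y,t)$. Subadditivity of digit sums gives $I_q^{[2]}+tI_q^2\subset I_{2q}$ when $q$ is a power of two. It also gives $I_qI_{q'}\subset I_{q+q'}$ when the binary expansions of $q$ and $q'$ have disjoint supports. By \eqref{eq:prod} and \eqref{eq:frob}, $\gamma^{2q}\in I_q$ for every $q$.

Now let $q=2n-s$. If $a,b\le n$, then \eqref{eq:binom} and $\alpha(j)\le\log_2(j+1)$ bound the exponent of $t$ from below by
\[
i+\nu\binom{a+b}{a}\ \ge\ i+\alpha-2\log_2(s+i+1)\ \ge\ \alpha-2\log_2(s+1)-2\ \ge\ k.
\]
Hence $\gamma^{2q}\in(x^{n+1},y^{n+1},t^k)$. Equivalently, $\gamma^{2q}$ vanishes equivariantly in the total cofibre of the square
\[
(F^0/F^k)\Gamma(Y;2q\sigma-aL_1-bL_2),\qquad a,b\in\{0,n+1\}.
\]
The nowhere zero sections give null-homotopies of the two fibrewise maps $S^{-(n+1)L_j}\to S^0$. Their smash product gives an equivariant map from this square to the square which has the same entry at $a=b=0$ and is zero elsewhere. So $(F^0/F^k)\Gamma(Y;2q\sigma)$ is an equivariant retract of the total cofibre, and the lemma follows.
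\end{proof}

\subsection{Proof of Theorem \ref{thm:filt}}

We descend from $Y$ to $B$ at the cost of a further power of $\gamma$. For $X=P$ or $Y$, consider the cochain complex, starting in degree zero,
\[
C_X:\qquad H^*B\longrightarrow H^*X\xrightarrow{1+\iota}H^*X\xrightarrow{1+\iota}\cdots .
\]
Put $c_1=c_1(W)\bmod2$. The module $H^*P$ is free over $H^*B$ on $1$ and $x$, and $(1+\iota)x=c_1$. Hence the cohomology of $C_P$ is killed by $c_1$. The projective bundle relation for $\ad$ reads $w^3=wc_1$, so this cohomology is killed by $w^3$.

On $P\setminus Y$, the sign of $\langle Xv,v\rangle$ trivializes $\sigma$. So $w$ kills $H^*(P,Y)$, and hence the kernel and cokernel of $C_P\to C_Y$. It follows that $w^5$ kills the cohomology of $C_Y$.

Let $\Phi^i_m$ be the fibre of $\gr^i\Gamma(B;m\sigma)\to(\gr^i\Gamma(Y;m\sigma))^{h\iota}$. By (F3), $\pi_0\Phi^i_m$ is the hyper-Ext group $\Ext^{i,i}(\Ft,C_Y)$, with the Thom twist by $m\sigma$. This group has a natural filtration with $i+1$ layers, which are subquotients of $\Ext^{i-j,i}(\Ft,H^jC_Y)$ for $0\le j\le i$. Multiplication by $\gamma$ acts on $C_Y$ as $w$. Thus multiplication by $\gamma^{5(i+1)}$ is zero on $\pi_0\Phi^i_m$, for every $m$.

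Summing over $0\le i<k$, we see that $\gamma^{5k^2}$ kills $\pi_0$ of the fibre of
\[
(F^0/F^k)\Gamma(B;2q\sigma)\to\bigl((F^0/F^k)\Gamma(Y;2q\sigma)\bigr)^{h\iota}.
\]
Under the hypotheses of Lemma \ref{lem:Y}, $\gamma^{2q}$ lifts to this fibre, so $\gamma^{2q+5k^2}$ lifts to $F^k$.

Take $s=4\alpha^2$ and $k=\lfloor\alpha-2\log_2(s+1)-2\rfloor$. This is allowed for large $\alpha$ because $n\ge2^\alpha-1$. Then $2q+5k^2\le4n-3\alpha^2\le2N$, which proves the theorem. \qed

\subsection{Proof of Lemma \ref{lem:detect}}

We use the $v_1$-banded vanishing line for $S/2$ \cite[Proposition 15.8]{BHS}, with the constants of \cite{Chang}. In our notation it gives the following. For $j\ge25$, the map
\[
\pi_jF^{j+s}(S/2)\to\pi_j(J\wedge S/2)
\]
is surjective if $s\le j/2-3/2$, and its kernel is killed by $\tau^3$ if $s\ge j/5+5$.

Let $\Theta^kM$ be the fibre of $F^kM\to J\wedge M$. Suppose that $2\alpha-d\le j\le2\alpha$ and $\alpha/2\le k\le\alpha-d$. By the surjectivity statement, $\pi_1\Theta^k\Sigma^{-j}(S/2)$ injects into $\pi_1F^k\Sigma^{-j}(S/2)$, and likewise at level $k-3$. By the statement on kernels, $\tau^3$ therefore kills $\pi_1\Theta^k\Sigma^{-j}(S/2)$. Induction on the layers, using (F2), shows that $\tau^{3d}$ kills $\pi_1\Theta^k(M\wedge S/2)$ for $\alpha/2+3d\le k\le\alpha-d$.

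By (F2) there is an exact sequence
\[
\pi_1\Theta^k(M\wedge S/2)\to\pi_0\Theta^{k-1}M\xrightarrow{\ \tilde2\ }\pi_0\Theta^kM,\qquad\tilde2\tau=2.
\]
If $z\in\pi_0\Theta^kM$ and $2z=0$, then $\tau z$ comes from the left-hand group, so $\tau^{3d+1}z=0$. Iterating, $2^ez=0$ implies $\tau^{e(3d+1)}z=0$, as long as the levels stay in the stated range.

It remains to bound the exponent of $\pi_0\Theta^{\alpha-d}M$. For a layer $S^{-j}$, the group $\pi_{j+1}J$ has order $O(\alpha)$. By (F1) and (F4), $\pi_0F^{\alpha-d}S^{-j}$ is killed by $2^{d+3}$. So we may take $e=O(d^2)$. Then $e(3d+1)=O(\alpha^{3/4})$, and the levels do stay in range when $\alpha$ is large.

Thus a power of $\tau$ kills $\pi_0\Theta^{\alpha-d}M$. The element in the lemma lifts to this group, so its image in $\pi_0M^\wedge_2$ is zero. \qed

\subsection{$K$-theory of the Grassmannian}

Let $u=L_1-1$ and $v=L_2-1$ be the $K$-theoretic Chern roots of $W$. The ring $K(\Gr)$ is the ring of symmetric polynomials in $u,v$ modulo the complete symmetric polynomials of degrees $n$ and $n+1$. The Schur polynomials $s_{a,b}$, $0\le b\le a\le n-1$, form a basis, and $\omega=s_{n-1,n-1}$ is the class of the top cell. The element $W=2+u+v$ is rationally invertible.

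\begin{lemma}\label{lem:theta}
The element $2^N/W$ lies in $K(\Gr)$ and is congruent to $\omega$ modulo $2$.
\end{lemma}
\begin{proof}
The geometric series gives
\[
2^N/W=\sum_{j=2}^{2n}(-1)^j\,2^{\,j-\alpha-1}(u+v)^{2n-j}.
\]
For $j=2$ and $j=3$, the power $(u+v)^{2n-j}$ is the Catalan number $\frac1n\binom{2n-2}{n-1}$ times a single basis element. This number has valuation $\alpha-1$. So the first term is an odd multiple of $\omega$ and the second is even.

Let $j\ge4$. The coefficients of $(u+v)^{2n-j}$ in the Schur basis are differences of binomial coefficients $\binom{a+b}{a}$ with $b\le a\le n$ and $a+b=2n-j$. Since $j=2(n-a)+(a-b)$, we have $\alpha(n-a)+\alpha(a-b)\le j-2$. By \eqref{eq:binom}, these coefficients have valuation at least $\alpha-j+2$. So all remaining terms are even.
\end{proof}

For a module with conjugation, let $\hH^+$ be the invariants modulo the norms $z+\bar z$. Let $\hH^-$ be the anti-invariants modulo the elements $z-\bar z$. Write $c$ and $r$ for complexification and realification. We use Bousfield's lemma \cite{Bousfield} (see also \cite{Zibrowius}): for a spectrum with $K^1=0$, complexification and multiplication by $\eta$ induce isomorphisms
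\begin{equation}\label{eq:bous}
\hH^+(K^0)\cong KO^0/r\oplus KO^4/r,\quad\hH^-(K^0)\cong KO^2/r\oplus KO^6/r,\quad KO^{2i}/r\cong KO^{2i-1}.
\end{equation}
We call the two summands of $\hH^+$ \emph{real} and \emph{symplectic}. An invariant element is a complexification exactly when its class in $\hH^+$ is real. If $\hH^-=0$, then $KO^1=0$, and so $c$ is injective on $KO^0$.

In what follows, $Z$ denotes $\Gr$, $\Gr_\ell$ or the pair $(\Gr,\Gr_\ell)$, with $\ell$ even. Put
\[
p=uv\,\overline{uv}=3-2(W+\overline W)+(\det W+\det\overline W)+c(\ad).
\]
This is a complexification. We have $\psi^3p=p\,\bigl((1+L_1+\overline L_1)(1+L_2+\overline L_2)\bigr)^2$, and the product in parentheses is $1+p$ modulo norms. Hence
\begin{equation}\label{eq:psi}
\psi^3p=p+p^3\quad\text{in }\hH^+(K(\Gr)).
\end{equation}

\begin{lemma}\label{lem:tate}
The group $\hH^-$ vanishes for $K(Z)$ and for $W\cdot K(Z)$. The group $\hH^+(K(Z))$ is real, with basis the classes $p^i$ for which $(2i,2i)$ is a cell of $Z$. The class of $W\omega$ in $\hH^+(W\cdot K(\Gr))$ is nonzero if and only if $n$ is even.
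\end{lemma}
\begin{proof}
Filter by skeleta. This gives a spectral sequence converging to $\hH^\pm$ with first page $H^*Z$, in which $H^{2j}Z$ contributes to the sign $(-1)^j$. Since $\bar u=-u+u^2-\cdots$ and $\overline W=W/\det W$, the first differential is $Sq^2$ for $K(Z)$ and $Sq^2+c_1$ for $W\cdot K(Z)$. On Schubert classes,
\begin{align*}
Sq^2s_{a,b}&=a\,s_{a+1,b}+(b+1)\,s_{a,b+1},\\
(Sq^2+c_1)s_{a,b}&=(a+1)\,s_{a+1,b}+b\,s_{a,b+1},
\end{align*}
where classes outside $Z$ are zero.

Before the cuts at $a=n$ and $b=n-\ell$ are imposed, each complex splits into acyclic $2\times2$ blocks and single classes $s_{i,i}$. Here $i$ is even in the first complex and odd in the second. The second complex also has half blocks along $b=0$. A block cut in just one direction remains acyclic. Since $\ell$ is even, a block is cut in both directions only in the second complex with $n$ odd, where $s_{n-1,0}$ survives if it is a cell of $Z$.

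All surviving classes have $a+b$ even. So the spectral sequence collapses and $\hH^-=0$. The leading term of $p^i$ is $s_{2i,2i}$, which gives the stated basis. For the pair, $\hH^+(K(Z))$ injects into $\hH^+(K(\Gr))$, so it too is real. Finally, $s_{n-1,n-1}$ survives in the second complex exactly when $n$ is even.
\end{proof}

\subsection{Proof of Theorem \ref{thm:K}}

Let $h$ be $KO$ or $K$, and write $\sigma$ also for the tautological line bundle on $\RP^\infty$. For a virtual bundle $V$ on $\Gr$, let $h^*(Z;V)$ be the cohomology of the Thom spectrum of $-V\otimes\sigma$ over $Z\times\RP^\infty$. Let $B_Z$ be the preimage of $Z$ in $B$, and let $h^*(B_Z;m)$ be the cohomology of the Thom spectrum of $-m\sigma$ over it. Up to homotopy, $B$ is the sphere bundle of $\ad\otimes\sigma$. This gives the Gysin sequence
\begin{equation}\label{eq:gysin}
h^i(Z;m-\ad)\xrightarrow{\ \phi\ }h^i(Z;m)\to h^i(B_Z;m)\to h^{i+1}(Z;m-\ad),
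\end{equation}
compatible with $\psi^3$ and with multiplication by $\gamma$.

\paragraph{The complex groups.} For $m=2q+2$, the group $K^0(Z;m)$ is $K(Z)[\sigma]/(\sigma^2-1)$ times a Thom class $U_m$. We have
\[
\overline{U}_m=(-\sigma)^{m/2}U_m,\qquad\gamma^m=(1-\sigma)^{q+1}U_m=2^q(1-\sigma)U_m.
\]
The bundle $(\R\oplus\ad)\otimes\sigma$ has a Thom class given by the maps $\lambda+iX:W\to W\otimes\sigma$. Its Euler class is $W(1-\sigma)$, and conjugation divides the Thom class by $\det W$. This describes $K^0(Z;m-\ad)$ for odd $m$.

If $V\in\{m,m-\ad\}$ has odd rank, use the Gysin sequence of $\sigma$. It shows that multiplication by $\gamma$ identifies $K^0(Z;V)$ with $(1-\sigma)K^0(Z;V+1)$. All the groups $K^1(Z;V)$ vanish. For even $m$ it follows that $\phi$ is injective, with image $W\cdot K(Z)\,(1-\sigma)U_m$. We thus identify
\begin{equation}\label{eq:ident}
K^0(Z;m-\ad)=W\cdot K(Z)\qquad(m\text{ even}),
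\end{equation}
compatibly with conjugation.

For $m=2q+2$, the class $\gamma^m$ therefore vanishes in $K^0(B;m)$ exactly when $2^q\in W\cdot K(\Gr)$. By Lemma \ref{lem:theta} this means $q\ge N$. In particular $\gamma^{2N}\ne0$.

\paragraph{The real groups.} We need only even $m$ and $m\equiv5\pmod8$. The standard calculation for real projective spaces gives two facts. For odd $j$, the generator of $K^0(\mathrm{pt};j)$ is real if $j\equiv\pm1$ and symplectic if $j\equiv\pm3\pmod8$. The class $U_m$ is real if $m\equiv0$ and symplectic if $m\equiv4\pmod8$.

The modules $K^0(Z;m)$ with $m\equiv2\pmod4$, and $K^0(Z;m-\ad)$ with $m\equiv5\pmod8$, have two summands exchanged by conjugation. So $\hH^\pm$ vanishes for them. In the other cases Lemma \ref{lem:tate} applies. From \eqref{eq:bous} we obtain the following for these values of $m$.
\begin{enumerate}
\item[(a)] For $V=m$ and $V=m-\ad$, we have $KO^1(Z;V)=0$, and $c$ is injective on $KO^0(Z;V)$.
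\item[(b)] $KO^{-1}(Z;m)=0$ unless $8\mid m$. If $8\mid m$, it is the sum of two copies of $\hH^+(K(Z))$. This identification respects $\psi^3$, because $\psi^3U_m=(2+\sigma)^{-m/2}U_m\equiv U_m\pmod2$.
\item[(c)] If $m\equiv5\pmod8$, every invariant element of $K^0(Z;m-\ad)$ is a norm.
\end{enumerate}

\paragraph{The Euler class in $KO$.} Let $m=2q+2$ with $q\ge N$. By (a), $\gamma^m$ vanishes in $KO^0(B;m)$ exactly when the element $2^q$ of \eqref{eq:ident} is a complexification. For $q>N$ it is twice an invariant element, hence a norm. For $q=N$, Lemma \ref{lem:theta} shows that its class in $\hH^+$ is that of $W\omega$. By Lemma \ref{lem:tate}, this class is zero for odd $n$.

For even $n$ the class is nonzero. It comes from the generator of $K^0(\mathrm{pt};m-3)$ on the top cell of $\Gr$, whose dimension is $4n-4\equiv4\pmod8$. It is therefore real exactly when $m-3\equiv\pm3\pmod8$. The exceptions are $m\equiv2,4\pmod8$, which for $m=2N+2$ means $\alpha\equiv0,3\pmod4$. We conclude that, for even $m\ge2N+2$,
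\begin{equation}\label{eq:KO}
\gamma^m\ne0\text{ in }KO^0(B;m)\iff m=2N+2,\ \ n\text{ is even and }\alpha\equiv0,3\ (\mathrm{mod}\ 4).
\end{equation}

Now let $n$ be even and $\alpha\equiv2\pmod4$, so that $2N+1\equiv5\pmod8$. If $\gamma^{2N+1}$ vanished on $B$, then by (c) its class in $K^0(\Gr;2N+1)$ would be the image under $\phi$ of a norm. Multiplying by $\gamma$ would make $2^N$ a norm in $W\cdot K(\Gr)$, which it is not. This completes the proof of (i).

\paragraph{Part (ii) for even $m$.} From now on $Z=(\Gr,\Gr_\ell)$. We first show that, for even $m$ and $h=KO$ or $K$,
\begin{equation}\label{eq:inj}
h^0(B_Z;m)\to h^0(B;m)\quad\text{is injective.}
\end{equation}
Both groups are cokernels of $\phi$. Suppose that $z\in h^0(Z;m)$ maps to $\phi(z')$ on $\Gr$. Since $\phi$ is injective on $\Gr_\ell$, the class $z'$ restricts to zero there, so it lifts to a class $z''$ on $Z$. Then $z-\phi(z'')$ maps to zero on $\Gr$. It is zero, because $c$ and $K^0(Z;m)\to K^0(\Gr;m)$ are injective. This proves \eqref{eq:inj}.

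Suppose that the number $m$ in (ii) is even. By \eqref{eq:KO} and \eqref{eq:inj}, $\gamma^{\eps-1}\xi$ vanishes in $KO^0(B_Z;m)$. Its class in $J$-theory therefore lies in the cokernel of $\psi^3-1$ on $KO^{-1}(B_Z;m)$. By \eqref{eq:gysin} and the injectivity of $\phi$, the latter group is a quotient of $KO^{-1}(Z;m)$. By (b) we are done unless $8\mid m$.

The case $8\mid m$ arises only in the starred entries with $n$ regular. By \eqref{eq:psi}, if $i'=i-2^{\nu(i)+1}$ is positive, then
\[
(\psi^3-1)p^{i'}=p^{i'}\bigl((1+p^2)^{i'}-1\bigr)=p^i+\text{higher powers of }p.
\]
The basis elements $p^i$ of $\hH^+(K(Z))$ have $n-\ell\le2i\le n-1$. Regularity gives $2^{\nu(i)+1}\le\alpha^{1/5}$ for all of them, so $2i'\ge n-\ell'$. By descending induction on $i$, all of $\hH^+(K(Z))$ lies in the image of $\psi^3-1$ on $\hH^+(K(\Gr,\Gr_{\ell'}))$. Hence our class vanishes on the pair $(B,B_{\ell'})$.

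\paragraph{Part (ii) for odd $m$.} Here $n$ is even, $\alpha\equiv3\pmod4$ and $m=2N+3\equiv5\pmod8$. For $j\in\{m-1,m\}$, statements (a) and (b) give $KO^1(Z;j-\ad)=0$ and $KO^{-1}(Z;j)=0$.

Let $R'\to R$ be the map of function spectra which induces $\phi$ in $KO$-theory. Since $\pi_{-1}R'=0$, passing to connective covers does not change $\pi_0$ and $\pi_1$ of its cofibre. Since $\pi_1R=0$, neither does the further passage to the Eilenberg--Mac Lane spectra of $\pi_0R'$ and $\pi_0R$. Taking the fibre of $\psi^3-1$ therefore gives an isomorphism
\[
J^0(B_Z;j)\cong\frac{\{(z,z')\in KO^0(Z;j)\oplus KO^0(Z;j-\ad):\ (\psi^3-1)z=\phi z'\}}{\{(\phi z'',(\psi^3-1)z''):\ z''\in KO^0(Z;j-\ad)\}},
\]
compatible with multiplication by $\gamma$.

Represent $\gamma\xi\in J^0(B_Z;m-1)$ by $(z,z')$. The class $\gamma^{2N+2}$ vanishes in complex $K$-theory, so \eqref{eq:inj} gives $cz=\phi\theta$ for some $\theta\in K^0(Z;m-1-\ad)$. Injectivity of $\phi$ shows that $\theta$ is invariant under conjugation and that $cz'=(\psi^3-1)\theta$.

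By (c), $\gamma\theta$ is a norm, so $\gamma\theta=cz''$ for some $z''\in KO^0(Z;m-\ad)$. By (a),
\[
(\gamma z,\gamma z')=(\phi z'',(\psi^3-1)z'').
\]
Thus $\gamma^2\xi=0$ in $J^0(B_Z;m)$. This completes the proof of Theorem \ref{thm:K}, and with it that of Theorem \ref{thm:main}. \qed

\end{document}
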